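\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{latexsym}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\proof}{\noindent{\bf Proof}. }
\newcommand{\proofend}{$\Box$\bigskip}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Floating in every position: star bodies of any density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ulam asked whether a homogeneous solid that floats in equilibrium in every position must be a ball; in the plane this question leads to bicycle curves. We study it in $\R^d$, $d\geq 2$, for star bodies, that is, star-shaped solids with a continuous radial function. For $d\geq 3$, the known counterexamples have density $1/2$.

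We prove that the answer is negative for every density and in every dimension. Given any finite set of densities different from $1/2$, the star bodies that float in every position at all these densities are dense among all star bodies in the Hausdorff metric. They can be taken arbitrarily close to a ball, and either centrally symmetric or without any symmetry. Near the ball, the finite set cannot be replaced by an interval. The construction is based on a hyperbolic differential operator whose image is invisible to the water planes.
\end{abstract}

\section{Introduction and outline of results}

Is a solid of uniform density that floats in every position necessarily a ball? This is Ulam's Problem 19 in the Scottish Book \cite{SB}. Its plane version is a question about tire tracks. A {\it bicycle curve} is a closed curve along which two points can travel keeping both the chord and the arc between them of constant length. The boundary of a smooth convex plane body that floats in every position is such a curve, and the chords are the water lines; see \cite{Au,BLPT,BMO}.

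Tabachnikov \cite{Tab} asked which ratios of the arc to the perimeter occur for non-circular convex bicycle curves, and proposed to study higher dimensions as well. He showed that the ratios $1/3$ and $1/4$ force a circle, and that the circle can be deformed infinitesimally for only countably many ratios. We consider the corresponding question for floating bodies: which densities occur?

The model is the usual one. Let $K\subset\R^d$, $d\geq 2$, be a solid of density $\delta\in(0,1)$ relative to water, and let the unit vector $\xi$ point down. The {\it water plane} is the hyperplane $x\cdot\xi=t$ for which the cap $K\cap\{x\cdot\xi>t\}$ has volume $\delta\vol K$. We say that $K$ {\it floats at density $\delta$} if, for every $\xi$, the centroids of $K$ and of this cap lie on a line parallel to $\xi$. Thus ``floats'' will always mean ``floats in equilibrium in every position''. Passing to the complementary cap shows that the densities $\delta$ and $1-\delta$ are equivalent.

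There are easy examples that are disconnected or have holes, and to exclude them one commonly asks that $K$ be star-shaped \cite{Va,We2}. Let $S$ be the unit sphere in $\R^d$. A {\it star body} is a set
$$
K=\{r\theta:\ \theta\in S,\ 0\leq r\leq \rho(\theta)\}
$$
whose {\it radial function} $\rho$ is positive and continuous. Such a body is homeomorphic to a closed ball.

\begin{problem}
\label{p1}
For which $d$ and $\delta$ does some star body in $\R^d$, other than a ball, float at density $\delta$? For which $d$ and $\delta$ can it be centrally symmetric?
\end{problem}

Here is what is known. At density $1/2$, there are convex examples in the plane, due to Auerbach \cite{Au}, and in all dimensions $d\geq3$, due to Ryabogin \cite{Ry}. Earlier, V\'arkonyi \cite{Va} had found non-convex examples for $d=3$, and plane examples with fractal boundary appear in \cite{MR}. By a theorem of Schneider \cite{Sch} and Falconer \cite{Fa}, a centrally symmetric star body that floats at density $1/2$ is a ball.

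For $\delta\neq1/2$, Wegner \cite{We1} discovered families of plane examples that branch off the disc at special densities. In the opposite direction, rigidity of bicycle curves has been proved for the ratios $1/5$, $2/5$ and $1/6$ \cite{AK,AKZ,BMO}. For $d=3$, Wegner \cite{We2} obtained formal deformations of the ball at a countable set of densities. We know of no example in the literature with $d\geq3$ and $\delta\neq1/2$.

Some of Wegner's plane bodies float at several densities, although one cannot prescribe these densities. This suggests a second question.

\begin{problem}
\label{p2}
Which sets of densities can be served by a single star body, other than a ball?
\end{problem}

We solve Problem \ref{p1} completely and give a nearly complete answer to Problem \ref{p2} near the ball. The main result is Theorem \ref{main} in Section \ref{constr}:

\medskip
\noindent{\it Let $d\geq2$, and let $D\subset(0,1)\setminus\{1/2\}$ be a finite set. Every star body in $\R^d$ is a Hausdorff limit of star bodies that float at all densities from $D$. If it is symmetric about the origin, the approximating bodies can be chosen symmetric too.}
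\medskip

Thus non-spherical floating star bodies exist for all $d$ and $\delta$, and centrally symmetric ones exist if and only if $\delta\neq1/2$ (Corollary \ref{answer}). Theorem \ref{rigid} in Section \ref{restr} shows that, near the ball, $D$ cannot be uncountable.

We emphasize that the construction yields neither convexity nor any regularity of $\rho$ beyond continuity. The plane examples are therefore not claimed to be bicycle curves, and the convex versions of Problems \ref{p1} and \ref{p2} are not settled here.

The plan of the proof is as follows. In Section \ref{caps} we observe that floating becomes a {\it linear} condition on the indicator function of $K$, once the water planes are required to touch a fixed sphere. This condition holds for any rotationally symmetric distribution of mass, in particular for a ball with a blurred boundary. In Section \ref{oper} we find a differential operator $P$ such that adding $P\psi$ to the distribution does not affect the condition. It is hyperbolic, with the radius as time. In Section \ref{sharp} we replace the blurred layer by a much thinner one, folded into narrow radial teeth. The resulting error is very small modulo the image of $P$, and hyperbolicity lets us move it into the thin layer, where it is absorbed exactly. Repeating this, we obtain a star body (Theorem \ref{realize}).

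Finally, let us credit the ideas that we borrow. Improving a relaxed solution by ever faster oscillations is the method of convex integration, which goes back to Nash \cite{Nash}; differential potentials are used for this purpose in \cite{DS}. The cut-off argument of Lemma \ref{move} is the ``time-slice'' argument for wave equations, see \cite{Di}. The decomposition in Lemma \ref{levi} is the Levi condition for double characteristics \cite{MO}. A connection between integrals over spherical caps and the wave equation on de Sitter space is known, see, e.g., \cite{Nak}. Convex bodies whose caps of constant volume are cut off by the tangent planes of a sphere are studied in \cite{KO}.

\section{Formul\ae\ for caps}
\label{caps}

Denote by $B_a$ the closed ball of radius $a$ centered at the origin. For a bounded compactly supported function $f$ on $\R^d$, $\xi\in S$ and $t\in\R$, set
$$
V_f(\xi,t)=\int_{x\cdot\xi>t}f(x)\,dx,\qquad W_f(\xi,t)=\int (x\cdot\xi-t)_+\,f(x)\,dx .
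$$
We write $V_K$ and $W_K$ when $f$ is the indicator function of $K$.

\begin{lemma}
\label{crit}
Let $K$ be a star body whose centroid is the origin, and let $0<\delta<1$. Consider the following condition: for some $h\in\R$,
\begin{equation}
\label{lin}
V_K(\xi,h)=\delta\vol K\ \ \text{for all }\xi,\quad\text{and}\quad W_K(\xi,h)\ \text{does not depend on }\xi .
\end{equation}
{\rm (i)} If (\ref{lin}) holds, then $K$ floats at density $\delta$.\\
{\rm (ii)} If $K$ floats at a sequence of distinct densities converging to $\delta$, then (\ref{lin}) holds.
\end{lemma}

\proof For $0<\mu<\vol K$, define $t(\xi,\mu)$ by $V_K(\xi,t)=\mu$. The interior of $K$ is connected, so $t(\xi,\mu)$ is unique and continuous. Let $J(\xi)$ be the integral of the vector $x$ over the cap $K\cap\{x\cdot\xi>t(\xi,\mu)\}$, and set
\begin{equation}
\label{energy}
U(\xi,\mu)=\xi\cdot J(\xi)=W_K(\xi,t(\xi,\mu))+\mu\, t(\xi,\mu)=\int_0^\mu t(\xi,\mu')\,d\mu' .
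\end{equation}
The cap maximizes the integral of $x\cdot\xi$ among the subsets of $K$ of volume $\mu$. Hence
$$
(\xi-\xi')\cdot J(\xi')\leq U(\xi,\mu)-U(\xi',\mu)\leq(\xi-\xi')\cdot J(\xi).
$$
Since $J$ is continuous, the gradient of $U(\cdot,\mu)$ on $S$ is the tangential component of $J$. Therefore $K$ floats at density $\mu/\vol K$ if and only if $U(\cdot,\mu)$ is constant. Together with (\ref{energy}), this gives (i).

In case (ii), the function $\mu\mapsto U(\xi,\mu)-U(\xi',\mu)$ has zeros accumulating at $\mu=\delta\vol K$. At this point both the function and its derivative $t(\xi,\mu)-t(\xi',\mu)$ vanish. By (\ref{energy}), this is condition (\ref{lin}).
\proofend

\section{A hyperbolic operator}
\label{oper}

In this section and the next, we fix numbers
$$
0<h_1<\dots<h_m<a<b
$$
and the open shell $\Omega=\{a<|x|<b\}$. We write $x=r\theta$ with $r=|x|$.

Let $\partial=d/dt$, and let ${\cal A}$ be the linear span of the operators $t^j\partial^n$ with $0\leq j\leq n$ and $n-j$ even. By the Leibniz rule, ${\cal A}$ is closed under composition. Let $E=x\cdot\nabla$, and assign to every $Q\in{\cal A}$ a differential operator $\widehat Q$ on $\R^d$, linearly in $Q$, by the rule
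$$
\widehat{t^j\partial^n}=E(E-1)\cdots(E-j+1)\,\Delta^{(n-j)/2}.
$$
The order of $\widehat Q$ does not exceed that of $Q$. On functions $k(x\cdot\xi)$ with $\xi\in S$, the operators $E$ and $\Delta$ act as $t\partial$ and $\partial^2$. Hence
\begin{equation}
\label{plane}
\widehat Q\,\big(k(x\cdot\xi)\big)=(Qk)(x\cdot\xi).
\end{equation}
A differential operator is determined by its action on exponentials, so (\ref{plane}) implies that $Q\mapsto\widehat Q$ respects composition.

Set
$$
q(t)=\prod_{i=1}^m(t^2-h_i^2),\qquad M=\partial^{4m-2}\circ q^2\circ\partial^2 .
$$
The Leibniz rule shows that $M\in{\cal A}$. Let $P$ be the formal adjoint of $\widehat M$. It has order $4m$ and commutes with the orthogonal group. We write
$$
f\sim g\quad\text{if}\quad f-g=P\psi\ \text{ for some }\psi\in C_c^\infty(\Omega).
$$

\begin{lemma}
\label{invis}
Let $f\sim g$ be bounded compactly supported functions. Then, for all $\xi\in S$ and all $i$,
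\begin{equation}
\label{same}
\begin{gathered}
V_f(\xi,h_i)=V_g(\xi,h_i),\qquad W_f(\xi,h_i)=W_g(\xi,h_i),\\
\int f\,dx=\int g\,dx,\qquad \int xf\,dx=\int xg\,dx .
\end{gathered}
\end{equation}
\end{lemma}

\proof By (\ref{plane}), the integral of $(P\psi)(x)\,k(x\cdot\xi)$ is the value of $Mk$ on the test function $t\mapsto\int_{x\cdot\xi=t}\psi$. By approximation, this holds for every locally integrable $k$, with $Mk$ understood as a distribution. Take for $k$ the indicator function of $(h_i,\infty)$, or $(t-h_i)_+$, or $1$, or $t$. Then $k''$ is the derivative of the delta function at $h_i$, or this delta function, or zero. Since $q^2$ has a double zero at $h_i$, we have $Mk=0$ in all cases.
\proofend

\begin{lemma}
\label{levi}
One has
$$
P=A^2+A_1A+A_2,
$$
where $A,A_1,A_2$ are polynomials in $E$ and $\Delta$, the orders of $A_1$ and $A_2$ are at most $2m-1$ and $4m-2$, and $A$ has order $2m$ and principal symbol
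\begin{equation}
\label{symbol}
\prod_{i=1}^m\big((x\cdot\zeta)^2-h_i^2|\zeta|^2\big).
\end{equation}
\end{lemma}

\proof Set $Q=q\,\partial^{2m}$ and $Q_1=(6m-4)\,q'\partial^{2m-1}$; both belong to ${\cal A}$. Modulo operators of order at most $4m-2$,
\begin{align*}
M&=q^2\partial^{4m}+(8m-4)qq'\partial^{4m-1},\\
Q^2&=q^2\partial^{4m}+2m\,qq'\partial^{4m-1},\\
Q_1Q&=(6m-4)qq'\partial^{4m-1}.
\end{align*}
Hence $M=Q^2+Q_1Q+Q_2$, where $Q_2\in{\cal A}$ has order at most $4m-2$. Let $A$ and $A_1$ be the adjoints of $\widehat Q$ and $\widehat Q_1$, and let $A_2$ be the adjoint of $\widehat Q_2$ plus the commutator $AA_1-A_1A$. The adjoint of $E$ is $-E-d$, so these are polynomials in $E$ and $\Delta$. Formula (\ref{symbol}) is read off the definition of $\widehat Q$.
\proofend

Next we solve the Cauchy problem for $P$ in the shell.

\begin{lemma}
\label{cauchy}
For every $g\in C_c^\infty(\Omega)$ the equation $P\psi=g$ has solutions $\psi_a,\psi_b\in C^\infty(\overline\Omega)$ that vanish near the spheres $r=a$ and $r=b$, respectively. Moreover,
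$$
\|\psi_a\|_{C^{4m+1}}+\|\psi_b\|_{C^{4m+1}}\leq c\,\|g\|_{C^{j_0}},
$$
where $c$ and $j_0$ do not depend on $g$.
\end{lemma}

\proof We construct $\psi_a$; the case of $\psi_b$ is the same. Let $Y$ be a spherical harmonic with eigenvalue $-\lambda^2$ for the Laplacian on $S$, so that $\lambda=0$ or $\lambda\geq1$. On functions $\psi(r)Y(\theta)$, a polynomial in $E$ and $\Delta$ of order $n$ acts as an ordinary differential operator
$$
\sum_{j+2l\leq n}c_{jl}(r)\,\lambda^{2l}\,\partial_r^j
$$
with smooth coefficients on $[a,b]$. We use the same letters for these operators. By (\ref{symbol}), the terms of $A$ with $j+2l=2m$ are obtained by expanding
\begin{equation}
\label{polar}
\prod_{i=1}^m\Big((r^2-h_i^2)\,z^2+\frac{h_i^2\lambda^2}{r^2}\Big)
\end{equation}
and replacing $z^j$ by $\partial_r^j$. Since $h_m<a$, the leading coefficients of $A$ and $P$ do not vanish. Let $\psi(r)$ be the solution of $P\psi=g(r)$ with zero initial data at $r=a$. We estimate it for $\lambda\geq1$, with constants independent of $\lambda$. Set
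$$
|y|_n=\sum_{j=0}^n\lambda^{n-j}\,|y^{(j)}(r)| .
$$

First, if a function $y$ and its derivatives of order less than $2m$ vanish at $a$, then
\begin{equation}
\label{enest}
|y|_{2m-1}(r)\leq c\int_a^r|Ay| .
\end{equation}
Indeed, the vector $Z=(\lambda^{2m-1}y,\lambda^{2m-2}y',\dots,y^{(2m-1)})$ satisfies
$$
Z'=\lambda\, G(r)Z+O(|Z|+|Ay|),
$$
where the eigenvalues of the matrix $G(r)$ are the roots of (\ref{polar}) for $\lambda=1$, namely
$$
\pm\frac{\sqrt{-1}\ h_i}{r\sqrt{r^2-h_i^2}} .
$$
They are distinct and purely imaginary. Diagonalize $G(r)$ smoothly in $r$. In the new coordinates the term with $\lambda$ does not contribute to the derivative of $|Z|^2$, and Gronwall's inequality gives (\ref{enest}).

Now let $y=A\psi$. By Lemma \ref{levi},
\begin{equation}
\label{system}
A\psi=y,\qquad Ay=g-A_1y-A_2\psi .
\end{equation}
Applying (\ref{enest}) to both equations, we get
$$
\lambda^{2m-1}|\psi|_{2m-1}\leq c\int_a^r|y|_{2m-1},\qquad
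|y|_{2m-1}\leq c\int_a^r\big(|g|+|y|_{2m-1}+|\psi|_{4m-2}\big).
$$
Differentiating the equation $A\psi=y$ up to $2m-2$ times, we also get
$$
|\psi|_{4m-2}\leq c\,\big(\lambda^{2m-1}|\psi|_{2m-1}+|y|_{2m-1}\big).
$$
These three estimates and Gronwall's inequality imply
$$
|\psi|_{4m-2}+|y|_{2m-1}\leq c\max|g| .
$$
Differentiating (\ref{system}) further, we find by induction that
$$
\|\psi\|_{C^j[a,b]}\leq c_j(1+\lambda)^j\,\|g\|_{C^j[a,b]}\qquad\text{for all } j .
$$
This bound also holds for the single equation with $\lambda=0$.

Finally, expand $g\in C_c^\infty(\Omega)$ in an orthonormal basis of spherical harmonics. The $C^j$-norms of its coefficients are $O((1+\lambda)^{-2l}\|g\|_{C^{j+2l}})$ for every $l$. The multiplicities of the eigenvalues and the $C^j$-norms of the harmonics grow polynomially in $\lambda$. Hence the corresponding series of solutions converges in $C^\infty(\overline\Omega)$, and its sum $\psi_a$ satisfies the stated estimate. If $g$ vanishes for $r\leq a'$, so does every term of the series.
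\proofend

As a consequence, every function is equivalent to one supported in an arbitrarily thin layer that separates the two boundary spheres, whatever the shape of the layer.

\begin{lemma}
\label{move}
Let $\chi\in C^\infty(\overline\Omega)$ be equal to $1$ near $r=a$ and to $0$ near $r=b$. For every $g\in C_c^\infty(\Omega)$ there is $u\in C_c^\infty(\Omega)$ such that
$$
u\sim g,\qquad \supp u\subset\supp\nabla\chi,\qquad \|u\|_{C^1}\leq c\,\|\chi\|_{C^{4m+1}}\|g\|_{C^{j_0}},
$$
where $c$ does not depend on $g$ and $\chi$.
\end{lemma}

\proof Let $w=\psi_a-\psi_b$ and $u=-P(\chi w)$. Since $Pw=0$, the function $u$ vanishes wherever $\chi$ is locally constant. The function
$$
\psi=\chi\psi_a+(1-\chi)\psi_b=\psi_b+\chi w
$$
vanishes near both spheres, and $P\psi=g-u$. The estimate follows from Lemma \ref{cauchy}.
\proofend

\section{Sharpening a blurred boundary}
\label{sharp}

For $\nu\in\{1,2\}$, let $\varphi(x)=x_\nu/|x|$. This function is constant along rays, and its gradient vanishes only on the coordinate axis through the basis vector $e_\nu$. We show that fast oscillations in $\varphi$ are negligible modulo the image of $P$.

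\begin{lemma}
\label{osc}
Let $X$ be a compact subset of $\Omega$ disjoint from this axis. Let $H(x,s)$ be a smooth function that vanishes for $x\notin X$ and is $1$-periodic, with zero mean, in $s$. Then for all $j$ and $l$ there are functions $g_N\in C_c^\infty(\Omega)$ such that
$$
H(x,N\varphi(x))\sim g_N,\qquad \|g_N\|_{C^j}=O(N^{-l})\quad\text{as }N\to\infty .
$$
\end{lemma}

\proof Call the functions with the properties of $H$ admissible. For admissible $G$, the chain rule gives
$$
P\big(G(x,N\varphi(x))\big)=\sum_{k=0}^{4m}N^{4m-k}\,(P_kG)(x,N\varphi(x)),
$$
where $P_k$ are differential operators in $(x,s)$ whose coefficients depend only on $x$. Thus they preserve admissibility. Since $x\cdot\nabla\varphi=0$, Lemma \ref{levi} gives
$$
P_0=(h_1\cdots h_m)^4\,|\nabla\varphi|^{4m}\,\partial_s^{4m},
$$
and this operator is invertible on admissible functions. Taking $G=P_0^{-1}H$, we find
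$$
H(x,N\varphi)\sim-\sum_{k=1}^{4m}N^{-k}(P_kG)(x,N\varphi).
$$
Apply the same procedure to each term on the right, and so on. After $j+l$ rounds we obtain a finite sum of terms $N^{-k}H_k(x,N\varphi)$ with $k\geq j+l$, where $H_k$ are admissible and independent of $N$. This sum is $g_N$.
\proofend

Call a smooth function $f$ on $\R^d$ a {\it profile} if there are continuous functions $\rho_\pm$ on $S$, with $a<\rho_-<\rho_+<b$, such that
$$
f=1\ \text{ for } r\leq\rho_-(\theta),\qquad f=0\ \text{ for } r\geq\rho_+(\theta),
$$
$$
\partial_rf<0\ \text{ for }\rho_-(\theta)<r<\rho_+(\theta).
$$
We call $\rho_\pm$ the {\it edges} of $f$. The map $r\theta\mapsto(f(r\theta),\theta)$ is a continuous bijection of the compact layer $\{\rho_-\leq r\leq\rho_+\}$ onto $[0,1]\times S$. Its inverse is given by a continuous function $r=R(y,\theta)$, which decreases in $y$ from $R(0,\cdot)=\rho_+$ to $R(1,\cdot)=\rho_-$.

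Fix a smooth function $\beta$ on $\R$ that equals $1$ on $(-\infty,0]$, equals $0$ on $[1,\infty)$, and has $\beta'<0$ on $(0,1)$. If $f$ is a profile, then $\chi=\beta(2-3f)$ satisfies the assumptions of Lemma \ref{move}, and
\begin{equation}
\label{middle}
\supp\nabla\chi\subset\{1/3\leq f\leq2/3\}.
\end{equation}

The next lemma is the main step of the construction.

\begin{lemma}
\label{step}
Let $f$ be a profile with edges $\rho_\pm$, let $0<\eta<1/2$, and let $\nu\in\{1,2\}$. There is a profile $\tilde f\sim f$ whose edges $\tilde\rho_\pm$ have the following properties:\\
{\rm 1)} $\rho_-\leq\tilde\rho_-<\tilde\rho_+\leq\rho_+$;\\
{\rm 2)} $\tilde\rho_+-\tilde\rho_-<\eta$ on the band $\Sigma=\{\theta\in S:\ |\theta-e_\nu|\geq\eta,\ |\theta+e_\nu|\geq\eta\}$;\\
{\rm 3)} every $\theta\in S$ is within distance $2\eta$ of a point $\theta'$ with $\tilde\rho_-(\theta')>\rho_+(\theta')-\eta$.\\
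If $f$ is even, then $\tilde f$ can be chosen even.
\end{lemma}

\proof We start with a model of the teeth. Choose an even smooth function $\kappa$ that is positive on $(-1,1)$, vanishes elsewhere, and satisfies $\sum_{n\in\Z}\kappa(s+n)=1$. For $0<\sigma\leq1$ and $0\leq y\leq1$, set
$$
\kappa_\sigma(s)=\frac1\sigma\sum_{n\in\Z}\kappa\Big(\frac{s+n}{\sigma}\Big),\qquad
\Theta(y,s,\sigma)=\int_{-y/2}^{y/2}\kappa_\sigma(s-z)\,dz .
$$
The function $\Theta$ is smooth, and it is even and $1$-periodic in $s$. Since $\kappa_\sigma$ has integral $1$ over a period and $\kappa_1=1$, we have
\begin{equation}
\label{theta}
\Theta|_{y=0}=0,\qquad\Theta|_{y=1}=1,\qquad\int_0^1\Theta\,ds=y,\qquad\Theta|_{\sigma=1}=y .
\end{equation}
Let $\|s\|$ be the distance from $s$ to $\Z$. The derivative
$$
\partial_y\Theta=\tfrac12\big(\kappa_\sigma(s-y/2)+\kappa_\sigma(s+y/2)\big)
$$
is non-negative, and it is positive exactly when $\big|y-2\|s\|\big|<2\sigma$. Set
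$$
y_-=\max(0,2\|s\|-2\sigma),\qquad y_+=\min(1,2\|s\|+2\sigma).
$$
Then $\Theta=0$ for $y\leq y_-$, $\Theta=1$ for $y\geq y_+$, and $\partial_y\Theta>0$ in between. Note that $0<y_+-y_-\leq4\sigma$.

Choose $\sigma_0\in(0,1)$ so small that $|R(y,\theta)-R(y',\theta)|<\eta$ whenever $|y-y'|\leq4\sigma_0$. Choose an even smooth function $\sigma:S\to[\sigma_0,1]$ that equals $\sigma_0$ on $\Sigma$ and $1$ near $\pm e_\nu$. Define
$$
\Phi(x,s)=\Theta(f(x),s,\sigma(\theta)),\qquad F(x)=\Phi(x,N\varphi(x)),
$$
where $N$ is a large integer. Neither $\varphi$ nor $\sigma$ depends on $r$. Hence $F$ is a profile with the continuous edges
$$
\tilde\rho_-(\theta)=R(y_+,\theta),\qquad\tilde\rho_+(\theta)=R(y_-,\theta),
$$
where $y_\pm$ are evaluated at $s=N\varphi(\theta)$ and $\sigma=\sigma(\theta)$. Properties 1) and 2) follow. If $\theta'\in\Sigma$ and $N\varphi(\theta')\in\Z$, then $y_-=0$, so that $\tilde\rho_-(\theta')>\rho_+(\theta')-\eta$. For large $N$, every point of $\Sigma$ is within $\eta$ of such a point $\theta'$, and this gives 3).

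It remains to make $F$ equivalent to $f$ without changing its edges. By (\ref{theta}), the function $H(x,s)=\Phi(x,s)-f(x)$ satisfies the assumptions of Lemma \ref{osc}. Therefore
$$
F-f\sim g_N,\qquad\|g_N\|_{C^{j_0}}=O(N^{-4m-2}).
$$
Apply Lemma \ref{move} to $g_N$ and $\chi=\beta(2-3F)$. Since $\|\chi\|_{C^{4m+1}}=O(N^{4m+1})$, we obtain, using (\ref{middle}), a function $u$ with
$$
F-f\sim u,\qquad\supp u\subset\{1/3\leq F\leq2/3\},\qquad\|u\|_{C^1}=O(N^{-1}).
$$
The set of pairs $(x,s)\in\overline\Omega\times\R/\Z$ with $1/3\leq\Phi\leq2/3$ is compact, and $\partial_r\Phi<0$ on it. Hence $\partial_rF\leq-c_0$ on $\supp u$, where $c_0>0$ does not depend on $N$. For large $N$ it follows that $\tilde f=F-u$ is a profile with the same edges as $F$, and $\tilde f\sim f$.

If $f$ is even, then so is $F$, because $\varphi$ is odd and $\Theta$ is even in $s$. Since $P$ commutes with $x\mapsto-x$, we may then replace $u$ by its even part.
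\proofend

\begin{theorem}
\label{realize}
Let $f$ be a profile with edges $\rho_\pm$, and let $0<\eta<1/2$. There is a star body $K$, with radial function $\rho$, such that $\rho_-\leq\rho\leq\rho_+$ and the equalities (\ref{same}) hold for $f$ and the indicator function of $K$. Every $\theta\in S$ is within distance $2\eta$ of a point $\theta'$ with $\rho(\theta')>\rho_+(\theta')-\eta$. If $f$ is even, one can choose $K=-K$.
\end{theorem}

\proof Starting from $f$, apply Lemma \ref{step} repeatedly, with the parameters $\eta,\eta/2,\eta/4,\dots$ and with $\nu=1,2,1,2,\dots$. We obtain profiles $f_n\sim f$ whose inner edges increase and whose outer edges decrease with $n$. The bands of two consecutive steps cover $S$. By 1) and 2), the distance between the edges therefore tends to zero uniformly, and both edges converge uniformly to a continuous function $\rho$.

Let $K$ be the star body with radial function $\rho$. The functions $f_n$ converge to the indicator function of $K$ off the graph of $\rho$, which has measure zero. By Lemma \ref{invis} and dominated convergence, (\ref{same}) holds in the limit. The statement about $\theta'$ is property 3) of the first step. If all $f_n$ are even, so is $\rho$.
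\proofend

\section{Constructing floating bodies with given densities}
\label{constr}

\begin{theorem}
\label{main}
Let $d\geq2$, and let $D\subset(0,1)\setminus\{1/2\}$ be a finite set. Let $L\subset\R^d$ be a star body containing $B_a$ in its interior, and let $\eps>0$. Then there is a star body $K$ with the following properties:\\
{\rm 1)} $K$ floats in equilibrium in every position at every density from $D$;\\
{\rm 2)} $B_a\subset K\subset L$, and the Hausdorff distance between $K$ and $L$ is less than $\eps$;\\
{\rm 3)} the centroid of $K$ is the origin, and for each density from $D$ the water planes are tangent to a sphere centered at the origin.\\
If $L=-L$, then one can choose $K=-K$.
\end{theorem}

\proof Since the densities $\delta$ and $1-\delta$ are equivalent, we may assume that $D$ consists of numbers $1/2>\delta_1>\dots>\delta_m>0$. Let $\rho_L$ be the radial function of $L$. Choose $b>\max\rho_L$ and $a<a_1<a_2<\min\rho_L$, with $a_2$ so close to $a$ that
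$$
\vol(B_{a_2}\setminus B_a)<\delta_m\vol B_a .
$$
Consider the rotationally symmetric profile
$$
f_0=\beta\Big(\frac{r-a_1}{a_2-a_1}\Big).
$$
The functions $V_{f_0}(\xi,t)$ and $W_{f_0}(\xi,t)$ do not depend on $\xi$. As $t$ goes from $0$ to $a$, the first one decreases continuously from $\frac12\int f_0$ to a value less than $\delta_m\int f_0$. Hence there are numbers $0<h_1<\dots<h_m<a$ with
\begin{equation}
\label{levels}
V_{f_0}(\xi,h_i)=\delta_i\int f_0\,dx .
\end{equation}
We use Sections \ref{oper} and \ref{sharp} with these $h_i$, $a$ and $b$.

Next we find an equivalent profile whose outer edge is close to $\rho_L$. Let $\eta>0$ be small. Choose a smooth function $\rho_*$ on $S$ with
$$
\max(a_2,\rho_L-\eta)<\rho_*<\rho_L,
$$
and let
$$
f_*=\beta\Big(\frac{r-a_1}{\rho_*(\theta)-a_1}\Big).
$$
By Lemma \ref{move} with $\chi=\beta(2-3f_0)$, we have $f_*-f_0\sim u$ for a smooth function $u$ supported in $\{1/3\leq f_0\leq2/3\}$. For $0<\tau<1$, set
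$$
f=(1-\tau)f_0+\tau f_*-\tau u .
$$
Then $f\sim f_0$. The profile $(1-\tau)f_0+\tau f_*$ has edges $a_1$ and $\rho_*$, and $\partial_rf_0$ has a negative upper bound on $\supp u$. Hence, for small $\tau$, the function $f$ is also a profile with edges $a_1$ and $\rho_*$. If $L=-L$, we take $\rho_*$ even and replace $u$ by its even part, so that $f$ is even.

Apply Theorem \ref{realize} to $f$. By Lemma \ref{invis}, the resulting star body $K$ satisfies
$$
\vol K=\int f_0\,dx,\qquad\int_Kx\,dx=0,
$$
$$
V_K(\xi,h_i)=V_{f_0}(\xi,h_i),\qquad W_K(\xi,h_i)=W_{f_0}(\xi,h_i).
$$
In view of (\ref{levels}), condition (\ref{lin}) holds for each $\delta_i$. Lemma \ref{crit} now gives 1), and 3) holds with the spheres of radii $h_i$.

The radial function $\rho$ of $K$ lies between $a_1$ and $\rho_*$, so $B_a\subset K\subset L$. Every $\theta$ is within $2\eta$ of a point $\theta'$ with $\rho(\theta')>\rho_L(\theta')-2\eta$. Since $\rho_L$ is uniformly continuous, this gives 2) when $\eta$ is small enough.
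\proofend

\begin{coro}
\label{near}
Let $d$ and $D$ be as in Theorem \ref{main}, and let $\eps>0$. Among the star bodies $K$ with $B_1\subset K\subset B_{1+\eps}$ that float at all densities from $D$, there are centrally symmetric ones that are not balls, and there are ones with trivial symmetry group.
\end{coro}

\proof Take $a=1$ and $1<\rho_L<1+\eps$, and let $K_n\to L$ be bodies given by Theorem \ref{main}. If $L=-L$ is not a ball, then neither is the symmetric body $K_n$ for large $n$.

Now let $L$ be preserved by no orthogonal map except the identity $I$. A symmetry of $K_n$ fixes its centroid, so it is an orthogonal map. Any orthogonal map other than $I$ has a power at distance at least $1$ from $I$ in the operator norm. If infinitely many $K_n$ had non-trivial symmetries, a limit of such powers would be a non-trivial symmetry of $L$, a contradiction.
\proofend

We can now answer Problem \ref{p1}.

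\begin{coro}
\label{answer}
For every $d\geq2$ and every $\delta\in(0,1)$ there is a star body in $\R^d$, other than a ball, that floats at density $\delta$. There is such a body with $K=-K$ if and only if $\delta\neq1/2$.
\end{coro}

\proof For $\delta\neq1/2$, use Corollary \ref{near}. For $\delta=1/2$, non-spherical convex examples are given in \cite{Au} for $d=2$ and in \cite{Ry} for $d\geq3$, while a symmetric star body that floats at this density is a ball by \cite{Fa,Sch}; see also \cite[Section 3]{We2}.
\proofend

\begin{remark}
{\rm The density $1/2$ corresponds to $h=0$. In this case the symbol (\ref{symbol}) vanishes at $\zeta=\nabla\varphi$, and Lemma \ref{osc} fails: the walls of the teeth are tangent to water planes.}
\end{remark}

\begin{remark}
{\rm The infinitesimal deformations of the circle in \cite{Tab}, and of the sphere in \cite{We2}, exist only for a countable set of values of the parameter. Corollary \ref{near} does not contradict this, since our radial functions are close to a constant only in the uniform norm. Note also that most of the volume of the bodies constructed above lies in $B_{a_2}$; the boundary of $L$ is approached by thin teeth.}
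\end{remark}

\section{Restrictions on the set of densities}
\label{restr}

The finiteness of $D$ cannot simply be dropped from Theorem \ref{main}.

\begin{theorem}
\label{rigid}
Let $K\supset B_a$ be a star body whose centroid is the origin. Suppose that $K$ floats at an uncountable set of densities, and that the water planes for these densities meet the interior of $B_a$. Then $K$ is a ball.
\end{theorem}

\proof All but countably many points of the set of densities are non-isolated in it. By Lemma \ref{crit} (ii), there are uncountably many $h\in(-a,a)$ for which $W_K(\xi,h)$ does not depend on $\xi$.

Let $Y$ be a spherical harmonic of positive degree, and consider
$$
w(t)=\int_SW_K(\xi,t)\,Y(\xi)\,d\xi .
$$
The ball $B_a$ contributes nothing to $w$, by symmetry. By the Funk--Hecke formula \cite[Section 3.4]{Gr}, the remaining part of $K$ gives
$$
w(t)=\int_{K\setminus B_a}|x|\,Y\Big(\frac x{|x|}\Big)\,\Psi\Big(\frac t{|x|}\Big)\,dx,\qquad|t|<a,
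$$
where
$$
\Psi(z)=\int_z^1(s-z)\,p(s)\,(1-s^2)^{(d-3)/2}\,ds
$$
and $p$ is a polynomial. Since $\Psi''(z)=p(z)(1-z^2)^{(d-3)/2}$, the function $\Psi$ extends holomorphically to the unit disc. Hence $w$ is analytic on $(-a,a)$. It has uncountably many zeros there, so it vanishes identically.

Thus $W_K(\xi,t)$ and $V_K(\xi,t)=-\partial_tW_K(\xi,t)$ do not depend on $\xi$ for $|t|<a$. At $t=0$ this means that the integrals
$$
\int_{\theta\cdot\xi>0}\rho(\theta)^d\,d\theta\qquad\text{and}\qquad\int_S(\theta\cdot\xi)_+\,\rho(\theta)^{d+1}\,d\theta
$$
do not depend on $\xi$. The hemispherical transform is injective on continuous odd functions, and the cosine transform on continuous even functions \cite[Section 3.4]{Gr}. The first integral therefore shows that $\rho$ is even, and then the second shows that $\rho$ is constant.
\proofend

\begin{coro}
For every closed interval $I\subset(0,1)$ there is $\eps>0$ with the following property. If a star body $K$ with centroid at the origin satisfies $B_1\subset K\subset B_{1+\eps}$ and floats at uncountably many densities from $I$, then $K$ is a ball.
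\end{coro}

\proof A cap of $K$ that misses the interior of $B_1$ has volume at most $\vol(B_{1+\eps}\setminus B_1)$. For small $\eps$, all water planes for densities from $I$ therefore meet the interior of $B_1$, and Theorem \ref{rigid} applies.
\proofend

\begin{remark}
{\rm The proof of Theorem \ref{rigid} uses only that the levels $h$ accumulate in $(-a,a)$. Hence, for infinitely many densities from $I$, no non-spherical body close enough to the ball has both properties 1) and 3) of Theorem \ref{main}. Without property 3), we do not know whether such a body can float at a countably infinite set of densities.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} O. Asipchuk, M. Kosmakov. Fourier harmonics and pentagonal rigidity in the planar Ulam floating body problem. arXiv:2611.18381.

\bibitem{AKZ} O. Asipchuk, M. Kosmakov, P. Zatitskii. Rigidity in the planar Ulam floating body problem with perimetral density $\sigma=1/6$. Int. Math. Res. Not. (2026), rnag203; arXiv:2604.10330.

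\bibitem{Au} H. Auerbach. Sur un probl\`eme de M. Ulam concernant l'\'equilibre des corps flottants. Studia Math. 7 (1938), 121--142.

\bibitem{BLPT} G. Bor, M. Levi, R. Perline, S. Tabachnikov. Tire tracks and integrable curve evolution. Int. Math. Res. Not. (2020), 2698--2768.

\bibitem{BMO} J. Bracho, L. Montejano, D. Oliveros. Carousels, Zindler curves and the floating body problem. Period. Math. Hungar. 49 (2004), 9--23.

\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr. The Euler equations as a differential inclusion. Ann. of Math. 170 (2009), 1417--1436.

\bibitem{Di} J. Dimock. Algebras of local observables on a manifold. Comm. Math. Phys. 77 (1980), 219--228.

\bibitem{Fa} K. Falconer. Applications of a result on spherical integration to the theory of convex sets. Amer. Math. Monthly 90 (1983), 690--693.

\bibitem{Gr} H. Groemer. Geometric applications of Fourier series and spherical harmonics. Cambridge Univ. Press, 1996.

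\bibitem{KO} \'A. Kurusa, T. \'Odor. Spherical floating bodies. Acta Sci. Math. (Szeged) 81 (2015), 699--714.

\bibitem{MR} Y. Martinez-Maure, D. Rochera. Fractal solutions to the two-dimensional floating body problem. arXiv:2611.11309.

\bibitem{SB} R. D. Mauldin (ed.). The Scottish Book, 2nd ed. Birkh\"auser, 2015.

\bibitem{MO} S. Mizohata, Y. Ohya. Sur la condition de E. E. Levi concernant des \'equations hyperboliques. Publ. Res. Inst. Math. Sci. 4 (1968), 511--526.

\bibitem{Nak} F. Nakata. Wave equations and the LeBrun--Mason correspondence. arXiv:0907.0928.

\bibitem{Nash} J. Nash. $C^1$ isometric imbeddings. Ann. of Math. 60 (1954), 383--396.

\bibitem{Ry} D. Ryabogin. A negative answer to Ulam's Problem 19 from the Scottish Book. Ann. of Math. 195 (2022), 1111--1150.

\bibitem{Sch} R. Schneider. Functional equations connected with rotations and their geometric applications. Enseign. Math. 16 (1970), 297--305.

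\bibitem{Tab} S. Tabachnikov. Tire track geometry: variations on a theme. Israel J. Math. 151 (2006), 1--28.

\bibitem{Va} P. V\'arkonyi. Neutrally floating objects of density $1/2$ in three dimensions. Stud. Appl. Math. 130 (2013), 295--315.

\bibitem{We1} F. Wegner. Floating bodies of equilibrium. Stud. Appl. Math. 111 (2003), 167--183.

\bibitem{We2} F. Wegner. Floating bodies of equilibrium in three dimensions. The central symmetric case. arXiv:0803.1043.

\end{thebibliography}

\end{document}
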